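\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\lk}{\operatorname{lk}}

\title[Two or infinitely many closed characteristics]{A linking criterion for two or infinitely many closed characteristics in $\bR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rational homology sphere smoothly embedded in $\bR^4$ has two or infinitely many closed characteristics, unless it carries an invariant measure whose action vanishes and whose linking number with every closed characteristic vanishes. We assume neither the contact type condition nor non-degeneracy. For a real analytic Hamiltonian, we show that on almost every energy level such a measure cannot be a combination of periodic measures and the Liouville measure. This is a partial answer to a question of Prasad.
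\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{HWZ}, Hofer, Wysocki and Zehnder showed that a strictly convex hypersurface in $\bR^4$ has either two or infinitely many closed characteristics. Following work in the non-degenerate case \cite{CGHP,CDR}, Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CGHHL} extended this dichotomy to all contact forms on closed $3$-manifolds whose contact structure has torsion Chern class. The recent preprint \cite{Birk} constructs a Birkhoff section for every Reeb flow in dimension three.

Much less is known without the contact type condition, where closed characteristics need not even exist \cite{Seif}. Prasad \cite{Pr} proved that almost every compact regular level of a Hamiltonian on $\bR^4$ has at least two closed orbits, and infinitely many if all closed orbits are hyperbolic or Moser stable. He asked whether almost every level has two or infinitely many.

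Our first result identifies what must be present on a hypersurface for which the dichotomy fails. The action and the linking numbers of an invariant measure are defined in Section \ref{sec:linking}.

\begin{thm}\label{thm:main}
Let $Y\subset\bR^4$ be a closed connected smooth hypersurface with $H_1(Y;\bQ)=0$ which has finitely many closed characteristics. Either it has exactly two, or it carries an invariant probability measure with vanishing action and vanishing linking number with each closed characteristic.
\end{thm}

\begin{rem}
By McDuff's criterion \cite{McD}, $Y$ is of contact type exactly when no invariant probability measure has vanishing action. Theorem \ref{thm:main} therefore contains the theorem of \cite{CGHHL} for such hypersurfaces, and in particular for star-shaped ones. Our proof uses neither that theorem nor embedded contact homology.
\end{rem}

The simplest measure allowed by the second alternative is carried by two unlinked closed orbits of opposite action, as in a volume preserving Wilson plug \cite{Ku}. Our second result says that measures of this kind do not persist as the energy varies.

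\begin{thm}\label{thm:ae}
Let $H$ be a smooth function on $\bR^4$. For almost every $s\in\bR$ the following holds. Let $Y$ be a compact regular component of $H^{-1}(s)$ with $H_1(Y;\bQ)=0$ and finitely many closed orbits. Assume that $H$ is real analytic, or that no simple closed orbit in $Y$ has $1$ as an eigenvalue of its linearised return map. Then every convex combination of the periodic measures and the Liouville measure has non-zero linking number with some closed orbit.
\end{thm}

\begin{cor}\label{cor}
In the situation of Theorem \ref{thm:ae}, $Y$ has exactly two closed orbits unless it carries an invariant probability measure with vanishing action and linking numbers which is not a combination of periodic measures and the Liouville measure. In particular, it has exactly two if every non-periodic ergodic measure is the Liouville measure. \qed
\end{cor}

\begin{rem}
This falls short of a full answer to Prasad's question. Besides the hypotheses on $H_1(Y;\bQ)$ and on degenerate orbits, we have not been able to exclude, on almost every level, the measures which remain in Corollary \ref{cor}.
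\end{rem}

We follow Fish and Hofer \cite{FH1,FH2} and Prasad \cite{Pr} in stretching holomorphic curves along all levels near $Y$; as in \cite{Pr}, these are plane curves of arbitrary degree. The basic difficulty is that area does not control the length of the slices of such a curve. Our remedy is to perturb the symplectic form so that a thin tube about each closed orbit rotates rigidly. The tube then supports a Thom form which is non-negative on holomorphic curves, like those used for inflation in \cite{LM}. Linking numbers become monotone along each curve, and together with the action they bound lengths. The tubes also provide many parallel orbits on which to place point constraints, which is how we treat degenerate orbits.

The passage from linking numbers of measures to Birkhoff sections is that of \cite{Fried,CDHR}. Theorem \ref{thm:ae} rests on a differential inequality in the energy parameter, in the tradition of Struwe's monotonicity argument \cite{St}.

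\section{Linking numbers of invariant measures}\label{sec:linking}

Throughout, $Y$ is a rational homology sphere in $(\bR^4,\omega=d\lambda_0)$, and $X$ is a vector field spanning $\ker\omega|_Y$. We orient $Y$ by $\eta\wedge\omega$, where $\eta(X)=1$. We write $\gamma_1,\dots,\gamma_n$ for the simple closed orbits, $T_i$ for their periods, and $\Gamma$ for their union.

\subsection{Definitions}
Choose oriented coordinates $(t,w)\in\bR/\bZ\times\bC$ near $\gamma_i=\{w=0\}$ with $dt(X)>0$, and put $\varphi=\arg(w)/2\pi$. Let $\theta_i$ be the rotation number of the linearised flow in these coordinates. The linking number with $\gamma_i$ is represented by a closed $1$-form $\zeta_i$ on $Y\setminus\gamma_i$ which equals $d\varphi+\kappa_i\,dt$ near $\gamma_i$, for some constant $\kappa_i$. The function $\zeta_i(X)$ is bounded. We define a symmetric matrix by
\[
Q_{ij}=\lk(\gamma_i,\gamma_j)\quad(i\neq j),\qquad Q_{ii}=\theta_i+\kappa_i .
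\]

\begin{defin}
The {\bf action} and the {\bf linking numbers} of an invariant probability measure $\mu$ are
\[
A(\mu)=\int\lambda_0(X)\,d\mu,\qquad
\Lk_i(\mu)=\int_{Y\setminus\gamma_i}\zeta_i(X)\,d\mu+\frac{Q_{ii}}{T_i}\,\mu(\gamma_i).
\]
We say that $\mu$ is {\bf unlinked} if $\Lk_i(\mu)=0$ for all $i$.
\end{defin}

These functionals are integrals of bounded Borel functions, so they respect the ergodic decomposition. We shall see in Lemma \ref{lem:cont} that they are continuous.

\subsection{Birkhoff sections}
We need four known results.
\begin{enumerate}
\item If a linear combination of the $\Lk_i$ is positive on every invariant probability measure, then a sublink of $\Gamma$ bounds a Birkhoff section (\cite{Fried}; see the appendix of \cite{CDHR}).
\item An orientation and area preserving homeomorphism of $S^2$ has two or infinitely many periodic points \cite{Fr}.
\item If such a homeomorphism of a closed surface of genus at least two has finitely many periodic points, then some iterate is isotopic to the identity relative to its fixed point set \cite{LC2}.
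\item A Hamiltonian homeomorphism of a closed surface of positive genus has infinitely many periodic points \cite{LC1}.
\end{enumerate}

\begin{lem}\label{lem:birk}
If no invariant probability measure is unlinked, then $n=2$.
\end{lem}

\begin{proof}
The image of $(\Lk_1,\dots,\Lk_n)$ is compact, convex and misses the origin, so (1) applies. Let $S$ be the interior of a connected Birkhoff section, and $\hat S$ the closed surface obtained by filling in its punctures. The return map extends to an area preserving homeomorphism $F$ of $\hat S$ with finitely many periodic points.

Suppose that $\hat S$ has positive genus. Apply (3) to an iterate which fixes the punctures; if $\hat S$ is a torus, first lift an iterate to a cover of higher genus branched over the punctures. We obtain an iterate $G$ which is isotopic to the identity on $\hat S$ and acts trivially on $H_1(S;\bZ)$. In genus at least two, the isotopy fixes the punctures.

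Given a loop $a$ in $S$, a chain in $S$ bounding $G(a)-a$ closes up, with the cylinder of flow lines over $a$, to a $2$-cycle in $Y$. Since $\omega$ is exact and vanishes on the cylinder, the chain has zero area. Hence $G$ is Hamiltonian, contradicting (4).

Thus $\hat S$ is a sphere, and $F$ has two periodic points by (2). One of them is fixed, so both are. Punctures lying over the same closed orbit are permuted cyclically by $F$, so the two points correspond to distinct closed orbits.
\end{proof}

\section{A rigid model near closed orbits}\label{sec:model}

We work in a neighbourhood $W=I\times Y$ of $Y=\{0\}\times Y$, with coordinate $s\in I$, such that each $\{s\}\times\gamma_i$ is a closed characteristic of its level. From now on, $X$ is the Hamiltonian vector field of $s$, normalised by $\omega(\partial_s,X)=1$. The forms $\zeta_i$ extend to the complements of the cylinders $I\times\gamma_i$.

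\subsection{Normal forms}
Each cylinder $I\times\gamma_i$ is symplectic. After shrinking $I$, the symplectic neighbourhood theorem provides coordinates $(s,t,w=x+iy)$ in which
\begin{equation}\label{eq:normal}
\omega=dh\wedge dt+dx\wedge dy,\qquad h=p(s)+q_s(t,w)+O(|w|^3),
\end{equation}
with $p'>0$ and $q_s$ quadratic in $w$. We choose the product structure on $W$ to agree with these coordinates. The characteristics of a level are the graphs of solutions to $\dot x=h_y$, $\dot y=-h_x$. In particular, $R_\vartheta=-\pi\vartheta|w|^2$ generates rotation by $\vartheta$ turns.

We are free to prescribe the symplectic trivialisation of the normal bundle. Dropping the index $i$, write $\theta(s)$ for the rotation number on level $s$.
\begin{itemize}
\item If the monodromy $M(0)$ has non-real eigenvalues, we arrange that $q_s=R_{\theta(s)}$.
\item Otherwise $2\theta(0)\in\bZ$, and $M(s)$ or $-M(s)$ has a real logarithm which depends smoothly on $s$ near $0$. We arrange that $q_s=R_{\theta(0)}+a_s(e^{-2\pi i\theta(0)t}w)$, where the quadratic form $a_s$ does not depend on $t$.
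\end{itemize}

We also choose a non-decreasing {\bf slope} $\vartheta(s)$. This is the constant $\theta(0)$, except that in Section \ref{sec:ae} we take $\vartheta=\theta$ for orbits of the first kind with $\theta'>0$. In every case, passing to a rotating frame shows that, for $u\in[0,1]$,
\begin{equation}\label{eq:rot}
(1-u)q_s+uR_{\vartheta(s)}\ \text{ has rotation number }\ (1-u)\theta(s)+u\vartheta(s).
\end{equation}

\begin{rem}\label{rem:collar}
For Theorem \ref{thm:main} we may choose $W$ ourselves. Near each $\gamma_i$, write $\omega|_Y=dh_0\wedge dt+dx\wedge dy$ with $h_0=O(|w|^2)$. Pick a $1$-form $\eta_0$ on $Y$ which is positive on the characteristics and equals $dt$ near $\Gamma$. A neighbourhood of $Y$ is symplectomorphic to $(I\times Y,\omega|_Y+d(s\eta_0))$, in which \eqref{eq:normal} holds with $h=s+h_0$. No hypothesis on the orbits is needed.
\end{rem}

\subsection{The perturbation}
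Fix a smooth function $\chi\colon\bR\to[0,1]$ which equals $1$ on $(-\infty,-2]$ and vanishes on $[-1,\infty)$. For large $\nu$, set
\[
h_\nu=h+\chi\big(\nu^{-1}\log|w|\big)\big(p(s)+R_{\vartheta(s)}-h\big).
\]
We add $(h_\nu-h)\,dt$ to $\lambda_0$ near each cylinder, cutting off by a fixed function of $s$ near $\partial I$. We then shrink $I$ so as to ignore the cutoff. Write $\tilde\lambda_0$, $\tilde\omega=d\tilde\lambda_0$ and $\tilde X$ for the resulting objects. They converge uniformly to $\lambda_0$, $\omega$ and $X$ as $\nu\to\infty$. We call the invariant region $|w|\le e^{-2\nu}$ the {\bf rigid tube}.

\begin{lem}\label{lem:blowup}
Let $\nu_m\to\infty$ and $s_m\to s$. Let $w_m\colon[0,k]\to\bC\setminus0$ be trajectories of $h_{\nu_m}$ on level $s_m$ with $w_m(0)\to0$. A subsequence of $w_m/|w_m(0)|$ converges uniformly to a non-zero trajectory of one of the linear systems in \eqref{eq:rot}.
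\end{lem}

\begin{proof}
Let $V$ and $V'$ be the vector fields of $h$ and $R_\vartheta$. Since $p+R_\vartheta-h=O(|w|^2)$, the vector field of $h_\nu$ is
\[
(1-\chi)V+\chi V'+O(|w|/\nu).
\]
It is bounded by $C|w|$, with $C$ independent of $\nu$. Hence $\log|w_m|$ has bounded derivative, and the oscillation of $\chi(\nu_m^{-1}\log|w_m|)$ tends to $0$. Pass to a subsequence along which this function converges to a constant $u$, and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Thom forms}
Let $f$ be a fixed non-increasing function of $e^{2\nu}|w|$ which equals $1$ near $0$, vanishes near $[1,\infty)$, and has negative derivative on $[1/4,3/4]$. Define
\[
\tilde\lambda_i=\zeta_i-f\,(d\varphi-\vartheta_i\,dt),\qquad 1\le i\le n.
\]
In the rigid tube this equals $(1-f)(d\varphi-\vartheta_i\,dt)+(\vartheta_i+\kappa_i)\,dt$, so it is a smooth form on $W$. Its differential is supported in that tube, where
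\begin{equation}\label{eq:split}
\begin{aligned}
d\tilde\lambda_i&=f\vartheta_i'\,ds\wedge dt-df\wedge(d\varphi-\vartheta_i\,dt),\\
\tilde\omega&=\partial_sh_\nu\,ds\wedge dt+d(\pi|w|^2)\wedge(d\varphi-\vartheta_i\,dt).
\end{aligned}
\end{equation}
The bound $C|w|$ above shows that the functions $\tilde\lambda_i(\tilde X)$ are bounded independently of $\nu$.

If $\beta$ is a closed orbit of $\tilde X$ on level $s$ which is close to the $k$-fold cover of $\gamma_j$, then
\begin{equation}\label{eq:periods}
\int_\beta\tilde\lambda_i=kQ_{ij}\quad(i\ne j),\qquad
\int_\beta\tilde\lambda_j=k(\Theta+\kappa_j).
\end{equation}
Here $\Theta=\vartheta_j(s)$ if $\beta$ lies in the rigid tube. Otherwise $k\Theta$ is the winding number of $\beta$ about $w=0$, which is controlled by Lemma \ref{lem:blowup}.

We shall sometimes also add to $\tilde\lambda_0$ forms $g(t,w)\,dt$, cut off in $s$ as before. These are supported in finitely many fixed flow boxes $[0,1]\times D^2\subset Y\setminus\Gamma$ on which $\omega=dx\wedge dy$. We say that the total perturbation is {\bf small} if $\nu$ is large and $|g|+|d_wg|$ is small.

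\begin{lem}\label{lem:cont}
Consider a sequence of perturbations tending to $0$, and invariant probability measures $\mu_m$ of the perturbed flows on $Y$ which converge to $\mu$. Then $\int\tilde\lambda_i(\tilde X)\,d\mu_m$ converges to $A(\mu)$ if $i=0$, and to $\Lk_i(\mu)$ otherwise. Moreover, $\Lk_i$ is continuous.
\end{lem}

\begin{proof}
The measure $\mu$ is $X$-invariant, and the case $i=0$ is immediate. For $i\ge1$, let $F_{m,S}$ be the average of $\tilde\lambda_i(\tilde X)$ over time $S$ along the $m$-th flow. Averaging does not change its integral against $\mu_m$. Let $F_S$ be the corresponding average of $\zeta_i(X)$, extended by $Q_{ii}/T_i$ on $\gamma_i$, so that $\int F_S\,d\mu=\Lk_i(\mu)$.

For fixed $S$, the functions $F_{m,S}$ converge to $F_S$ locally uniformly away from $\gamma_i$. At $s=0$, all the systems \eqref{eq:rot} have rotation number $\theta_i$, so their trajectories make $k\theta_i+O(1)$ turns in time $k$. By Lemma \ref{lem:blowup}, there is a neighbourhood of $\gamma_i$ on which $F_S$, and $F_{m,S}$ for large $m$, lie within $C/S$ of $Q_{ii}/T_i$. It follows that
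\[
\limsup_m\Big|\int F_{m,S}\,d\mu_m-\Lk_i(\mu)\Big|\le 2C/S,
\]
and we let $S\to\infty$. The same argument without perturbation proves the last statement.
\end{proof}

\section{From plane curves to closed orbits}\label{sec:curves}

We embed a large ball containing $W$ in $\bC P^2$. The form $\tilde\omega$ extends to a symplectic form isotopic to a multiple of the standard one. A {\bf holomorphic current} is a locally finite sum of properly mapped holomorphic curves with positive integer weights. We use the following results.
\begin{itemize}
\item For every compatible almost complex structure on $\bC P^2$, there is a holomorphic current of degree $d$ through any $d(d+3)/2$ points \cite{Gr}.
\item In dimension four, consider holomorphic currents with locally bounded area for a smoothly convergent sequence of almost complex structures. A subsequence converges to a holomorphic current, both weakly and as point sets on compact subsets (\cite[Proposition 3.3]{Ta}; see also \cite{DW}).
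\end{itemize}

\subsection{Stretching}
Set $\eta=\tilde\omega(\partial_s,\cdot)$ and $\xi=\ker ds\cap\ker\eta$, so that
\[
\tilde\omega=ds\wedge\eta+\omega_\xi,
\]
where $\omega_\xi$ has kernel spanned by $\partial_s$ and $\tilde X$. Choose a compatible complex structure on $\xi$ which is standard in the rigid tubes. Given a positive function $\epsilon(s)$, we extend it by $J\partial_s=\epsilon^{-1}\tilde X$, and then to a compatible almost complex structure on $\bC P^2$.

Both $ds\wedge\eta$ and $\omega_\xi$ are non-negative on complex lines. Equation \eqref{eq:split} therefore implies that
\begin{equation}\label{eq:positive}
d\tilde\lambda_i\ge0\ \text{ on complex lines in $W$, for }0\le i\le n.
\end{equation}

Let $\Sigma$ be a holomorphic current of degree $d$. For almost every $s$, its intersection with level $s$ is a finite union $\alpha(s)$ of closed curves. We orient it as the boundary of the part of $\Sigma$ below that level, so that $\eta$ is positive on it. Define
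\[
T(s)=\int_{\alpha(s)}\eta,\qquad D(s)=\int_{\alpha(s)}|\pi_\xi|,
\]
where $\pi_\xi$ is the projection to $\xi$. If $a\tilde X+e$, with $e\in\xi$, is tangent to $\alpha(s)$, then the densities of $ds\wedge\eta$, $\omega_\xi$ and $|ds\wedge\pi_\xi|$ on the complex line it spans are $\epsilon a^2$, $|e|^2$ and $\epsilon a|e|$. Over any interval on which $\epsilon$ is constant, we obtain
\begin{equation}\label{eq:coarea}
\int T\,ds=\int_\Sigma ds\wedge\eta\le Cd,\qquad
\Big(\int D\,ds\Big)^2\le\epsilon\int T\,ds\int_\Sigma\omega_\xi .
\end{equation}

\begin{lem}\label{lem:slices}
Fix the perturbation. A sequence of slices on levels $s_m\to s$, with $T\le\Lambda$ and $D\to0$, has a subsequence which converges as currents to a sum of closed orbits of $\tilde X$ on level $s$ of total period at most $\Lambda$.
\end{lem}

\begin{proof}
There is a constant $T_0>0$ such that a component with $\int\eta<T_0$ eventually lies in a flow box. Integrating the differential of the time coordinate over it gives $\int\eta\le C\int|\pi_\xi|$, so the total length of such components tends to $0$. There are at most $\Lambda/T_0$ others. When parametrised by $\eta$, they solve the flow equation up to an error which tends to $0$ in $L^1$, and Gronwall's inequality completes the proof.
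\end{proof}

\subsection{Currents with ends of bounded period}
For the remainder of this section and in the next, we use the neighbourhood of Remark \ref{rem:collar}, with constant slopes, and we assume:
\begin{equation}\label{eq:hyp}
\text{no unlinked invariant probability measure has vanishing action.}
\end{equation}
We equip $\bR\times Y$, with coordinate $\tau$ on the first factor, with the translation invariant structure which is given on $\xi$ as above and satisfies $J\partial_\tau=\tilde X$.

\begin{prop}\label{prop:Z}
There is a constant $C_0$ such that the following holds for every sufficiently small perturbation and every $d$. Given $d(d+3)/2$ points of $\{0\}\times Y$, there is a holomorphic current $Z\subset\bR\times Y$ through them such that every sequence of translates of $Z$ going to infinity has a subsequence converging to $\bR\times\alpha$, where $\alpha$ is a sum of closed orbits of $\tilde X$ of total period at most $C_0d$.
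\end{prop}

\begin{proof}
In this proof, numbered constants are independent of the perturbation. Take $\epsilon$ constant, and let $\Sigma$ be a current of degree $d$ through the given points. Fix $s_0>0$ with $[-2s_0,2s_0]\subset I$.

By \eqref{eq:coarea}, each of the intervals $\pm[s_0,2s_0]$ contains a level on which $T\le C_1d$ and $D=O(\sqrt\epsilon)$. Since $\tilde\lambda_i(\tilde X)$ is uniformly bounded, on these two levels we have
\begin{equation}\label{eq:bound}
\Big|\int_{\alpha(s)}\tilde\lambda_i\Big|\le C_2d,\qquad 0\le i\le n,
\end{equation}
once $\epsilon$ is small. These integrals are monotone in $s$ by \eqref{eq:positive}, so \eqref{eq:bound} holds whenever $|s|\le s_0$.

By \eqref{eq:hyp} and convexity, some linear combination of $A,\Lk_1,\dots,\Lk_n$ exceeds $3$ on all invariant probability measures. Let $\lambda$ be the same combination of the forms $\tilde\lambda_i$. For small perturbations, Lemma \ref{lem:cont} shows that $\int\lambda(\tilde X)\,d\mu>2$ for every $\tilde X$-invariant probability measure on $Y$. A sufficiently long time average of $\lambda(\tilde X)$ therefore exceeds $2$ everywhere on $Y$. After adding an exact form to $\lambda$, we may assume that $\lambda(\tilde X)\ge1$ near $Y$. For $s$ near $0$, this gives
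\[
T(s)\le C_3d+C'D(s),
\]
where $C'$ depends on the perturbation but not on $\epsilon$.

Put $\tau=s/\epsilon$. On an interval of unit length in $\tau$, let $\bar T=\int T\,d\tau$ and $E=\int_\Sigma\omega_\xi$. By \eqref{eq:coarea} we have $\bar T\le C_3d+C'(\bar TE)^{1/2}$, and hence
\begin{equation}\label{eq:window}
\bar T\le2C_3d+C'^2E .
\end{equation}
The area over this interval is $\bar T+E$, which is therefore bounded. As $\epsilon\to0$, we obtain a limit $Z$ through the given points which satisfies \eqref{eq:window} and has $\int_Z\omega_\xi<\infty$.

Translates of $Z$ going to infinity subconverge to currents on which $\omega_\xi$ vanishes and $\bar T\le 2C_3d$. Such a current is tangent to the span of $\partial_\tau$ and $\tilde X$, so it is a sum of products of $\bR$ with orbits. The bound on $\bar T$ forces these orbits to be closed, and we take $C_0=2C_3$.
\end{proof}

We choose one such limit $\alpha_\pm$ at each end of $Z$. Stokes's theorem gives
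\begin{equation}\label{eq:stokes}
\int_Zd\tilde\lambda_i=\int_{\alpha_+}\tilde\lambda_i-\int_{\alpha_-}\tilde\lambda_i .
\end{equation}

\section{From holomorphic currents to linking}\label{sec:proof}

We continue to assume \eqref{eq:hyp}, and show that there is then no unlinked measure at all. Together with Lemma \ref{lem:birk}, this proves Theorem \ref{thm:main}.

Given $d$, we make our choices in the following order. We first choose the terms $g\,dt$, if any, so small that the only closed orbits on $Y$ of period at most $C_0d+1$ are covers of the $\gamma_i$. This is possible because, by compactness, such orbits lie near $\Gamma$, where $g$ vanishes. We then let $\nu$ be large.

Every closed orbit of $\tilde X$ on $Y$ of period at most $C_0d$ is now as close as we wish to a cover of some $\gamma_j$. By Lemma \ref{lem:blowup} and the integrality of winding numbers, it has $\Theta=\theta_j$ in \eqref{eq:periods}. Let $\Delta_j\in\bZ$ be the difference between the degrees of $\alpha_+$ and $\alpha_-$ in a tubular neighbourhood of $\gamma_j$. Equation \eqref{eq:stokes} becomes
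\begin{equation}\label{eq:QD}
0\le\int_Zd\tilde\lambda_i=(Q\Delta)_i,\qquad 1\le i\le n.
\end{equation}

\subsection{Periodic measures}

\begin{lem}
No invariant probability measure supported on $\Gamma$ is unlinked.
\end{lem}

\begin{proof}
Otherwise $Qc=0$ for a vector with $c_i\ge0$ and, say, $c_1>0$. Choose $d$ such that $N=d(d+3)/2$ exceeds $C_0d$, and take $g=0$. Place the $N$ points at distinct radii in the part of the first rigid tube where $df\ne0$.

Since $Q$ is symmetric, $\sum c_i(Q\Delta)_i=0$, and \eqref{eq:QD} forces $\int_Zd\tilde\lambda_1=0$. By \eqref{eq:split}, $\omega_\xi$ vanishes on $Z$ over the invariant open set where $df\neq0$. Hence $Z$ contains the product of $\bR$ with the orbit of each of the $N$ points. These orbits are distinct, and each is either non-closed or has period at least $1$. This contradicts the bound $C_0d$ on the period of $\alpha_+$.
\end{proof}

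\subsection{Non-periodic measures}
By a {\bf return} we mean a point $x\notin\Gamma$, together with times $t_m\to\infty$ at which its $X$-orbit converges to $x$. Closing the orbit segments by short arcs gives loops $K^m$ in $Y\setminus\Gamma$.

\begin{lem}\label{lem:closing}
Given finitely many returns, there are fixed flow boxes and, for all large $m$, terms $g\,dt$ tending to $0$ as $m\to\infty$, such that the $m$-th loop of each return is homotopic in $Y\setminus\Gamma$ to a closed orbit of the perturbed flow.
\end{lem}

\begin{proof}
Slide the base points along their orbits so that they lie on the entrance faces of disjoint flow boxes. Adjust $t_m$ so that each segment ends on the face where it starts. For a given $m$, move the initial points slightly so that the segments are pairwise disjoint.

In each box, join the final point of the corresponding segment to its initial point by a path in $D^2$. We may take its length to be at most twice their distance, and require it to avoid the finitely many other points at which any of the segments crosses the face. Let $g(t,\cdot)$ be an affine function which moves a point along this path, cut off in a disc about the moving point so small that it misses the other crossings. Then $|g|+|d_wg|$ is bounded by a fixed multiple of the length of the path, and each segment closes up.
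\end{proof}

\begin{lem}
Every unlinked invariant probability measure is supported on $\Gamma$.
\end{lem}

\begin{proof}
Suppose that $\mu$ is unlinked and $\mu(\Gamma)<1$. We shall apply Proposition \ref{prop:Z} with $d=1$, so that $\Delta$ lies in a finite set $\cD\subset\bZ^n$ which is independent of the perturbation. Write $y_\Delta=\sum\Delta_i\Lk_i$. We evaluate this on loops in $Y\setminus\Gamma$ as the linking number with $\sum\Delta_i\gamma_i$.

Let $\cD_-$ be the set of $\Delta\in\cD$ for which $y_\Delta$ is negative on all loops of some return, and choose one such return for each. If $\Delta\notin\cD_-$, then $y_\Delta$ is eventually non-negative along every return. By the ergodic and recurrence theorems, it is non-negative on every non-periodic ergodic measure. Define
\[
\cD_+=\{\Delta\in\cD\setminus\cD_-\ :\ Q\Delta\ge0\},\qquad y_*=\sum_{\Delta\in\cD_+}y_\Delta .
\]
The functional $y_*$ is non-negative on all ergodic measures and vanishes on $\mu$. It therefore vanishes on some non-periodic ergodic component of $\mu$.

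Atkinson's theorem \cite{At} states that, for an integrable function of mean zero with respect to an ergodic measure, almost every point has a return along which the integrals of the function tend to $0$. Linking numbers of loops lie in a discrete subgroup of $\bQ$, so we obtain a return on whose loops $y_*$ vanishes. Each summand $y_\Delta$, for $\Delta\in\cD_+$, then eventually vanishes on these loops as well.

Apply Lemma \ref{lem:closing} to this return and to those chosen for $\cD_-$. We obtain closed orbits $K_0$, and $K_\Delta$ for $\Delta\in\cD_-$, such that
\begin{equation}\label{eq:K}
y_\Delta(K_0)=0\quad(\Delta\in\cD_+),\qquad y_\Delta(K_\Delta)<0\quad(\Delta\in\cD_-).
\end{equation}
Choose $\nu$ so large that the support of $h_\nu-h$, and all closed orbits of period at most $C_0$, lie in a tubular neighbourhood of $\Gamma$ which misses these orbits. Let $Z$ pass through a point of $\{0\}\times K_0$, and let $\Delta$ be the associated vector.

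If $K$ is one of the orbits in \eqref{eq:K}, then $Z$ meets the holomorphic cylinder $\bR\times K$ in a compact set, because its limits at infinity avoid $K$. The intersection number is
\[
\lk(\alpha_+,K)-\lk(\alpha_-,K)=y_\Delta(K).
\]
By positivity of intersections, this is non-negative, and it is positive for $K=K_0$. The first fact shows that $\Delta\notin\cD_-$, so that $\Delta\in\cD_+$ by \eqref{eq:QD}. The second then contradicts \eqref{eq:K}.
\end{proof}

\section{Almost every energy level}\label{sec:ae}

The compact regular components of the levels of $H$ lie in countably many product neighbourhoods with $s=H$. Simple closed orbits without the eigenvalue $1$ lie on countably many orbit cylinders, by the implicit function theorem. Appendix \ref{sec:analytic} gives the corresponding statement for analytic $H$. We may therefore work in a neighbourhood $W$ as in Section \ref{sec:model}.

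Write $A_j(s)$ for the integral of $\lambda_0$ over $\{s\}\times\gamma_j$, so that $A_j'=T_j$. By Stokes's theorem, $\int_Y\zeta_j\wedge\omega=A_j$. Up to normalisation, this is the linking number of the Liouville measure with $\gamma_j$. Theorem \ref{thm:ae} is thus a consequence of the following statement.

\begin{prop}\label{prop:ae}
Let $B$ be the set of $s$ such that $\gamma_1,\dots,\gamma_n$ are the only closed orbits on level $s$, and there are numbers $a,c_i\ge0$, not all zero, with
\begin{equation}\label{eq:null}
aA_j(s)+\sum_ic_iQ_{ij}(s)=0\quad\text{for all }j.
\end{equation}
Then $B$ has measure zero.
\end{prop}

The set $B$ is Borel; assume that it has positive measure. Split it according to whether each monodromy has real eigenvalues, in which case $2\theta_i\in\bZ$, and otherwise according to the sign of $\theta_i'$. A smooth function vanishes to infinite order at a non-isolated zero. After replacing $B$ by a compact subset and translating $s$, we may therefore assume that $0\in B$ is a density point, and that each orbit is of one of three types:
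\begin{itemize}
\item[$(+)$] $\theta_i'>0$ on $I$, and $\theta_i$ is irrational on $B$;
\item[$(-)$] $\theta_i'<0$ on $I$;
\item[$(0)$] $\theta_i(s)-\theta_i(0)=O(|s|^{40})$ on $B$.
\end{itemize}
We take $\vartheta_i=\theta_i$ for type $(+)$, and $\vartheta_i=\theta_i(0)$ otherwise. Fix a solution to \eqref{eq:null} at $s=0$, and define
\[
\lambda=a\tilde\lambda_0+\sum_ic_i\tilde\lambda_i,\qquad
\psi=a\eta+\sum_ic_if\vartheta_i'\,dt ,
\]
where the $i$-th term of the last sum is supported in the $i$-th rigid tube. The form $\psi$ is a uniformly bounded non-negative multiple of $\eta$. By \eqref{eq:split},
\begin{equation}\label{eq:bulk}
d\lambda\ge ds\wedge\psi\ge0\quad\text{on complex lines.}
\end{equation}
We let $\delta>0$ be small, and set $\delta_0=\delta^{1/10}$ and $\Lambda=\delta^{-3}$. Below, constants are independent of $\delta$, $\nu$ and $\epsilon$.

\subsection{Periods of closed orbits}

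\begin{lem}\label{lem:orbit}
If $\delta$ is small and $\nu$ is large depending on $\delta$, then every closed orbit $\beta$ of $\tilde X$ of period at most $\Lambda$, on a level $s\in B\cap[-\delta_0,\delta_0]$, satisfies
\[
\operatorname{sign}(s)\int_\beta\lambda\le\frac65|s|\int_\beta\psi+C\delta^4\int_\beta\eta .
\]
\end{lem}

\begin{proof}
Since $B$ is compact, $\beta$ is close to a $k$-fold cover of some $\gamma_j$ when $\nu$ is large. Write $o(1)$ for terms which tend to $0$ with $1/\nu$, uniformly in $\beta$. Equations \eqref{eq:periods} and \eqref{eq:null} give
\[
\frac1k\int_\beta\lambda=a\big(A_j(s)-A_j(0)\big)+c_j\big(\Theta-\theta_j(0)\big)+o(1),
\]
while $k^{-1}\int_\beta\eta=A_j'(s)+o(1)$. The first term is bounded as required by the contribution of $a\eta$ to $\psi$. For the second we use Lemma \ref{lem:blowup} and \eqref{eq:rot}.

For type $(+)$, the rigid tube and all the limiting linear systems have irrational rotation number, so $\beta$ covers $\gamma_j$ itself. Then $f=1$ along $\beta$, $\Theta=\theta_j(s)$, and $|\theta_j(s)-\theta_j(0)|\le\frac65|s|\theta_j'(s)$.

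For the other types, $\Theta$ lies within $o(1)$ of the interval between $\theta_j(0)$ and $\theta_j(s)$. Hence $\operatorname{sign}(s)(\Theta-\theta_j(0))$ is at most $o(1)$ for type $(-)$, and at most $C\delta_0^{40}+o(1)$ for type $(0)$.
\end{proof}

\subsection{Point constraints}
Fix $\nu$ as in Lemma \ref{lem:orbit}. Choose the stretching function to equal $\delta$ for $|s|\le\delta$, and a small constant $\epsilon$ for $2\delta\le|s|\le\delta_0$. Given a holomorphic current $\Sigma$, define
\[
\Phi(r)=\int_{\Sigma\cap\{|s|\le r\}}d\lambda,\qquad
\Psi(r)=\int_{\alpha(r)}\psi+\int_{\alpha(-r)}\psi .
\]

\begin{lem}\label{lem:gain}
There is a constant $c>0$ such that, for small $\delta$ and every $\epsilon$, some holomorphic current $\Sigma$ satisfies $\Phi(\delta)\ge c$. Its degree is at most $C\delta^{-1/2}$ if $\psi\not\equiv0$, and at most $C\delta^{-3/2}$ if $\psi\equiv0$.
\end{lem}

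\begin{proof}
Assume first that $a=0$. Choose $i$ with $c_i>0$, of type $(+)$ if possible. Let $N=\lceil\delta^{-1}\rceil$ if it is of type $(+)$. Otherwise $\psi\equiv0$, and we let $N=\lceil\delta^{-3}\rceil$. In the $i$-th rigid tube, put
\[
v=e^{2\nu}e^{-2\pi i\theta_i(0)t}w,\qquad
\Omega=e^{4\nu}\omega_\xi+(N\delta)^{-1}ds\wedge dt .
\]
For a fixed small $\rho>0$, we may choose $N$ disjoint boxes
\[
|s|\le\delta,\qquad 1/4\le t\le3/4,\qquad|v-v_l|\le\rho N^{-1/2}
\]
in the region $1/4\le|v|\le3/4$.

Use $(s/\delta,\ t,\ N^{1/2}(v-v_l))$ as coordinates on each box. In both cases $N^{1/2}|\vartheta_i(s)-\theta_i(0)|$ tends to $0$ with $\delta$. Hence $J$ and $N\Omega$ converge smoothly, uniformly in $l$, to a compatible pair with constant coefficients. Let $\Sigma$ be a current of degree $d\le C\sqrt N$ through the centres of the boxes. By the monotonicity lemma for holomorphic curves, it has $\Omega$-area at least $c'/N$ in each box, and so at least $c'$ in their union.

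For type $(+)$, \eqref{eq:split} gives $\Omega\le C\,d\lambda$ on complex lines in the boxes, and we are done. Otherwise it gives $e^{4\nu}\omega_\xi\le C\,d\lambda$, while the second term of $\Omega$ contributes at most $Cd/N\delta\le C\delta^{1/2}$.

If $a>0$, use instead a fixed Darboux flow box away from $\Gamma$, in which $\omega=ds\wedge dt+dx\wedge dy$. We may choose $\partial_s$ and the complex structure on $\xi$ to be standard there. The same argument applies with $v=w$ and $N=\lceil\delta^{-1}\rceil$, since $a\tilde\omega\le d\lambda$ on complex lines.
\end{proof}

\subsection{A differential inequality}

\begin{proof}[Proof of Proposition \ref{prop:ae}]
Take $\Sigma$ from Lemma \ref{lem:gain}. Call $r\in[2\delta,\delta_0]$ {\bf good} if both levels $\pm r$ lie in $B$, are regular for $\Sigma$, and satisfy $T\le\Lambda$ and $D\le\epsilon^{1/4}$. By \eqref{eq:coarea}, the last two conditions remove a set of measure at most $C\delta^{3/2}$ when $\epsilon$ is small. Since $0$ is a density point of $B$, the proportion of good values in each interval $[r,2r]\subset[2\delta,\delta_0]$ tends uniformly to $1$ as $\delta\to0$.

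Stokes's theorem gives $\Phi(r)=\int_{\alpha(r)}\lambda-\int_{\alpha(-r)}\lambda$. By Lemmas \ref{lem:slices} and \ref{lem:orbit}, once $\epsilon$ is small, every good $r$ satisfies
\[
\Phi(r)\le\tfrac65r\Psi(r)+C\delta .
\]
The function $\Phi$ is non-decreasing, so $\Phi(r)\ge c$, and for small $\delta$ we obtain
\begin{equation}\label{eq:ode}
\Phi(r)\le\tfrac54r\Psi(r).
\end{equation}
If $\psi\equiv0$, this is already a contradiction.

Otherwise $d\le C\delta^{-1/2}$. Choose a good $r_1\in[\delta_0/2,\delta_0]$ with $T(\pm r_1)\le Cd/\delta_0$. Then \eqref{eq:ode} gives
\[
\Phi(r_1)\le Cd\le C\delta^{-1/2}.
\]
On the other hand, \eqref{eq:bulk} implies that $\Phi'\ge\Psi$ almost everywhere. Thus $(\log\Phi)'\ge4/(5r)$ at almost every good $r$, and integrating gives
\[
\Phi(r_1)\ge c\,(r_1/\delta)^{4/5-o(1)}=\delta^{-18/25+o(1)}
\]
as $\delta\to0$. Since $18/25>1/2$, the two estimates are incompatible.
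\end{proof}

\appendix

\section{The case of analytic Hamiltonians}\label{sec:analytic}

\begin{lem}
If $H$ is real analytic, there are countably many orbit cylinders which contain, for almost every $s$, all isolated simple closed orbits on the regular part of level $s$.
\end{lem}

\begin{proof}
Every simple closed orbit is a zero of one of countably many analytic maps $G(s,w)=P_s(w)-w$, where $P_s$ is a local return map.

Let $M$ be a connected analytic submanifold of the domain of $G$. If $G$ does not vanish identically on $M$, each of its zeros on $M$ has finite order. Such a zero is therefore a regular zero of some partial derivative, possibly of order $0$, of a component of $G|_M$ in local coordinates. So the zeros of $G|_M$ lie on countably many connected analytic hypersurfaces of $M$. By induction on dimension, $G^{-1}(0)$ is a countable union of connected analytic submanifolds.

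Discard the critical values of $s$ on these submanifolds, which form a null set by Sard's theorem. On a remaining level, an isolated zero must lie on a submanifold of dimension $1$ on which $ds\neq0$. This is an orbit cylinder.
\end{proof}

\end{document}
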